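\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hadd}{\mathrm{Holant}^*_{\mathrm{add}}}
\newcommand{\Acc}{\mathrm{Accept}^*}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{\bf Dichotomy for Approximating Holant* Problems\\ with Unitary Signatures on Every Domain Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Holant$^*$ problem with unitary signatures asks for the amplitude of a quantum circuit between arbitrary product states. We classify the complexity of approximating this value to additive error, on every finite domain and for every finite set $\G$ of unitary signatures of any arities. We give an explicit and decidable criterion on $\G$. If it holds, the problem has a randomized polynomial time algorithm; otherwise the problem is BQP-complete. It follows that, given one-qudit preparations and measurements, the decision power of a gate set in any dimension is either contained in BPP or all of BQP. After a holographic transformation, a tractable set consists of classical reversible gates that control Clifford gates and permutations of registers. Larger domains require a new algorithm, which estimates a Clifford amplitude between arbitrary product states together with its phase. The hardness proof rests on a structure theorem for the signatures that a gate set leaves invariant.
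\end{abstract}

\section{Introduction}

Many counting problems are sums of products of local functions. In the Holant framework the variables are the edges of a graph, and the functions, called signatures, sit at its vertices. In a Holant$^*$ problem every unary signature may be used as well. The aim of the theory is to say which signature sets are easy and which are hard, by a criterion that explains the difference.

For exact evaluation on the Boolean domain this aim has been reached~\cite{LMW}. Larger domains have been harder. Cai, Lu and Xia~\cite{CLX} proved the first Holant$^*$ dichotomy beyond the Boolean domain, for one symmetric ternary function on domain size 3. They asked for dichotomies that are explicit, and they made holographic transformations on larger domains their main tool. Further classifications on domain size 3 are due to Cai and Ihm~\cite{CI25,CI26}, and on domain size 4 to Liu, Fan and Cai~\cite{LFC} and Li~\cite{Li}. Each of these theorems is tied to a particular small domain.

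When the signatures are unitary matrices, an acyclic signature grid is a quantum circuit and its value is an amplitude. Liu and Meng~\cite{LM} classified the exact evaluation of amplitudes between basis states for qubit gates. A quantum computer, however, does not evaluate an amplitude exactly. It approximates it to additive error~\cite{BFLW,AL}. For additive approximation the hardest problems are BQP-complete, and the question of what is easy becomes the question of which gate sets are weaker than a quantum computer.

Three kinds of weak gate sets are familiar: classical gates with phases, one-qubit gates, and Clifford gates. Aaronson, Grier and Schaeffer~\cite{AGS} asked whether other discrete families exist, and whether some gate set has intermediate power; see also~\cite{Aar}. Answers are known when all one-qudit gates are available~\cite{BB}, for commuting two-qubit Hamiltonians~\cite{BMZ}, and for Clifford gates and their conjugates~\cite{GS,BFK}. It is decidable whether a gate set eventually generates the whole unitary group~\cite{Iv,KFG}. That test does not determine computational power, since a gate set with a symmetry fails it and may still be universal.

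We prove an explicit dichotomy for the additive Holant$^*$ problem of every finite set of unitary signatures, on every domain size. The problem is BQP-complete unless the domain has the following structure. It splits into blocks, which we call colors, and each block is a product of registers. Every gate permutes the strings of colors. On each string of colors it applies a Clifford gate to some registers, and it moves each of the other registers separately. When this structure is present, the problem has a randomized polynomial time algorithm. We also show that every gate set generating a finite group on each number of wires has this structure.

On the Boolean domain the three familiar kinds cannot be mixed. From domain size 3 on they can, and unary signatures put the colors in superposition. Exponentially many different Clifford circuits then interfere, so their amplitudes are needed with their phases. Sampling Pauli operators, as in~\cite{FL}, gives only the modulus. The closest algorithms we know treat sparse operators between product states~\cite{VdN}, or one layer of non-Clifford gates between stabilizer states~\cite{ZZ}. Our main algorithmic step is to choose, for any product state, a product basis of stabilizer states that no Clifford circuit entangles much more than it entangles the given state.

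For hardness we split the domain as far as the gates allow. On each remaining piece we study the signatures $T$ all of whose tensor powers are fixed by the circuits. If a nondegenerate such $T$ is not a product of binary signatures, the piece is tractable. Otherwise a theorem of Guralnick and Tiep~\cite{GT} shows that the circuits generate a large Lie group, and connecting unary signatures to its Lie algebra produces a universal set of gates. The idea of combining~\cite{GT} with a polynomial ideal attached to the gate set is due to Ivanyos~\cite{Iv}.

Our theorem concerns additive approximation and unitary signatures. It does not classify exact Holant$^*$ problems, or the complexity of sampling all the outputs of a circuit.

\section{Preliminary}

\subsection{Definitions}

Let $V=\C^q$ with $q\ge2$. A \emph{gate} of arity $k$ is a unitary operator on $V^{\otimes k}$, viewed as a signature with $k$ input edges and $k$ output edges. A \emph{unary} is a unit vector of $V$. It is used as a source with one output edge or, conjugated, as a sink with one input edge. Throughout, $\G$ is a finite set of gates with algebraic entries. Unaries are part of the input. They are given up to normalization by vectors over a fixed number field, taken large enough for $\G$.

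A \emph{signature grid} $\Omega$ is a directed graph whose vertices carry unaries or gates of $\G$, with every edge joining an output to an input. Its value is
\[
\mathrm{Holant}_\Omega=\sum_{\sigma:E\to[q]}\ \prod_{w}F_w(\sigma|_{E(w)}),
\]
where $F_w$ is the signature at the vertex $w$. If $\Omega$ is acyclic, this is $\langle v|C|u\rangle$, where $C$ is a circuit on $n$ \emph{wires} and $u,v\in V^{\otimes n}$ are products of unaries. Permutations of wires cost nothing. If $f$ edges meet every directed cycle, cutting them gives
\begin{equation}\label{eq:cut}
\mathrm{Holant}_\Omega=q^f\,\langle v\otimes\phi^{\otimes f}|\,C\otimes I\,|u\otimes\phi^{\otimes f}\rangle,\qquad \phi=q^{-1/2}\textstyle\sum_a|a,a\rangle .
\end{equation}
We consider two problems.
\begin{itemize}
\item $\Hadd(\G)$. Given $\Omega$, a set of $f$ edges meeting every directed cycle, and $\epsilon>0$, approximate $q^{-f}\mathrm{Holant}_\Omega$ within $\epsilon$ with probability at least $2/3$. Time is measured in the input size and $1/\epsilon$.
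\item $\Acc(\G)$. Given a circuit $C$, a product $u$ of unaries and a projector $\Pi$ on $V$, decide whether $\langle u|C^\dagger(\Pi\otimes I)C|u\rangle$ is at least $2/3$ or at most $1/3$.
\end{itemize}
BPP and BQP denote classes of promise problems. A quantum computer solves the second problem directly and the first by the Hadamard test. If $S$ exchanges the first wire with an additional wire, then
\begin{equation}\label{eq:swap}
\langle u|C^\dagger(|a\rangle\langle a|\otimes I)C|u\rangle=\langle u\otimes a|C^\dagger SC|u\otimes a\rangle .
\end{equation}
Thus an acceptance probability is a sum of at most $q$ Holant values over $\G\cup\G^{-1}$.

\begin{fact}\label{fact:inv}
For a fixed gate $U$ and $\eta>0$, one can find $m\ge0$ with $\|U^m-U^{-1}\|\le\eta$ in time polynomial in $1/\eta$.
\end{fact}

This is Dirichlet's approximation theorem applied to the eigenvalues of $U$. It lets us use inverses of gates in our reductions.

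\subsection{Holographic Reduction}

For a unitary $T$ on $V$, replace each gate $U$ of arity $k$ by $T^{\otimes k}U(T^\dagger)^{\otimes k}$ and each unary $u$ by $Tu$. This holographic transformation~\cite{Val} preserves the value of every grid. Since all unaries are available, neither problem depends on the orthonormal basis of $V$.

\subsection{Notations}

A \emph{register} is a tensor factor of dimension at least 2. On a register of prime dimension $p$, let $X|j\rangle=|j+1\rangle$ and $Z|j\rangle=e^{2\pi ij/p}|j\rangle$. On a product of such registers, a \emph{Pauli operator} is a phase times a tensor product of operators $X^aZ^b$. Different primes may occur together. A unitary between two such products is \emph{Clifford} if it conjugates Pauli operators to Pauli operators. A \emph{stabilizer state} is a common eigenvector of a maximal commuting group of Pauli operators.

A \emph{slice} of a tensor is obtained by applying linear functionals to some of its factors. We write $\fa^{(i)}$ for a space of operators $\fa$ acting on the $i$-th factor of a tensor product.

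\subsection{Known Theorems}

\begin{theorem}[Gottesman--Knill theorem with phases; see~\cite{Bra,KPS,CCLL}]\label{thm:GK}
The amplitude between two basis states of a circuit over a fixed finite set of algebraic Clifford gates can be computed exactly in polynomial time.
\end{theorem}

\begin{theorem}[Solovay--Kitaev theorem; see~\cite{Kup}]\label{thm:SK}
Let a compact connected semisimple matrix group be densely generated by a fixed finite set of algebraic matrices, closed under inverses. A word in this set that approximates a given element within $\eta$ can be found in time polynomial in $\log(1/\eta)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{GT}}]\label{thm:GT}
Let $M$ be a complex vector space with $\dim M>6$, and let $\mathbf H$ be $GL(M)$, $O(M)$ or $Sp(M)$. Let $H\le\mathbf H$ be Zariski closed, with reductive identity component. If $H$ and $\mathbf H$ have the same fixed vectors in $M^{\otimes4}\otimes(M^*)^{\otimes4}$, then $H\supseteq[\mathbf H,\mathbf H]$.
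\end{theorem}

The proof of Theorem~\ref{thm:GT} uses the classification of finite simple groups. We also use Cartier's theorem that an affine group scheme over $\C$ is reduced~\cite[\S11.4]{Wat}.

\section{Statement of the Dichotomy Theorem}

\begin{definition}
A \emph{splitting} of $V$ is an orthogonal decomposition $V=\bigoplus_{c\in\Lambda}V_c$, together with a unitary identification of each $V_c$ with a (possibly empty) tensor product of registers. Each register is declared either \emph{free} or \emph{Clifford}, and Clifford registers have prime dimension. The elements of $\Lambda$ are \emph{colors}. For $\bc\in\Lambda^k$ put $V_\bc=V_{c_1}\otimes\cdots\otimes V_{c_k}$.

A gate $U$ of arity $k$ is \emph{adapted} to the splitting if it maps each $V_\bc$ onto some $V_{\bc'}$ by a tensor product $U_{\rm cl}\otimes U_{\rm fr}$ of the following kind. The factor $U_{\rm cl}$ is a Clifford unitary from the Clifford registers of $\bc$ to those of $\bc'$. The factor $U_{\rm fr}$ matches the free registers of $\bc$ bijectively with those of $\bc'$, and applies a unitary to each. Both factors may depend arbitrarily on $\bc$.
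\end{definition}

\begin{theorem}\label{thm:main}
Let $q\ge2$, and let $\G$ be a finite set of gates on $\C^q$ with algebraic entries.
\begin{enumerate}
\item If there is a splitting to which every gate of $\G$ is adapted, then $\Hadd(\G)$ has a randomized polynomial time algorithm and $\Acc(\G)$ is in BPP.
\item Otherwise $\Acc(\G)$ is BQP-complete, and $\Hadd(\G)$ is BQP-complete under Turing reductions. This holds already for acyclic grids with unaries from a fixed finite set.
\end{enumerate}
\end{theorem}

The proof also gives a statement about groups, in which unaries and complexity classes play no part.

\begin{theorem}\label{thm:group}
Suppose $\G$ is adapted to no splitting. There is $\gamma>1$ such that, for all large $N$, the closure of the group of circuits on $N$ wires has a compact simple Lie group of rank at least $\gamma^N$ as a subquotient. In particular, if the circuits on each number of wires form a finite group modulo scalars, then $\G$ is adapted to a splitting.
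\end{theorem}

\noindent{\bf Remarks:} 1. The criterion is decidable. There are finitely many shapes of splittings, and finitely many Clifford unitaries of each size up to a phase. So the criterion is a first order sentence over the reals with algebraic parameters. For the same reason, the splitting and the factors of the gates can be taken algebraic.\\
2. The free unaries matter. Take $V=\C^2\otimes\C^2$, let a universal gate set act on the first factors, and allow preparation and measurement only in the Bell basis. Every qubit touched by a gate then starts maximally mixed. The acceptance probabilities are given by normalized traces, as in the one clean qubit model~\cite{KL}.

\subsection{Canonical Forms for Small Domains}

For $q=2$ and $q=3$ there are three tractable forms that use the whole domain uniformly. After one holographic transformation, all gates are monomial matrices, or all gates are Clifford, or all gates are wire permutations followed by one-wire unitaries. For $q=2$ there are no others.

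For $q=3$, with domain $\{B,G,R\}$, there are exactly two more. In both, $B$ is one color and $\{G,R\}$ is another, consisting of a single register. That register is Clifford in one form and free in the other. For $q=4$ a color can also consist of two registers.

\section{Tractability}\label{sec:tract}

Consider the following gates on $\{B,G,R\}$. Two of them fix $B$ and act on the qubit $\{G,R\}$ as the Hadamard gate and the phase gate. A third exchanges wires 2 and 3 when wire 1 is $B$. A fourth applies CNOT to wires 2 and 3 when wire 1 is $B$ and the other two are not. With the unary $(1,1,1)/\sqrt3$ on every wire, a circuit runs exponentially many Clifford computations in superposition. Their inputs need not be stabilizer states, and the sinks make them interfere. Nevertheless the set is tractable.

In this section we prove part 1 of Theorem~\ref{thm:main}. The main step is the following lemma.

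\subsection{A Stabilizer Basis for a Product State}

\begin{lemma}\label{lem:basis}
For every $q$ there is a constant $K$ with the following property. Let $H=\bigotimes_iH_i$, where each $H_i$ is a product of prime registers and has dimension $D_i\le q$. Let $u=\bigotimes_iu_i$ be a unit vector. One can compute in polynomial time an orthonormal basis $\mathcal B_i$ of each $H_i$, consisting of stabilizer states, such that the following holds.

If $C:H\to H'\otimes H''$ is Clifford and $|\langle v'\otimes v''|C|u\rangle|\ge\epsilon>0$ for some unit vectors $v',v''$, then $Cx$ has Schmidt rank at most $\epsilon^{-K}$ for every $x$ in the product basis $\bigotimes_i\mathcal B_i$.
\end{lemma}

\begin{proof}
The Pauli operators of $H_i$ modulo phases form an abelian group $A_i$ of order $D_i^2$. Put $A=\bigoplus A_i$ and choose representatives $W(a)$. Then $W(a)W(b)=\omega(a,b)W(b)W(a)$ for a nondegenerate alternating bicharacter $\omega$, whose values on $A_i$ are $D_i$-th roots of unity. Let
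\[
\beta(a)=|\langle u|W(a)|u\rangle|=\textstyle\prod_i\beta(a_i).
\]
Expanding $|u_i\rangle\langle u_i|$ in Pauli operators gives, for $a\in A_i$,
\begin{equation}\label{eq:dual}
\sum_{b\in A_i}\beta(b)^2\omega(a,b)=D_i\,\beta(a)^2 .
\end{equation}

\noindent{\bf The basis.}
Start with $L_i^0=0$. As long as $L_i^{t-1}\ne(L_i^{t-1})^\perp$ in $A_i$, choose $e_{it}\in(L_i^{t-1})^\perp\setminus L_i^{t-1}$ with $\beta(e_{it})$ largest. Let $L_i^t$ be generated by $L_i^{t-1}$ and $e_{it}$. After at most $t_0=\lfloor\log_2q\rfloor$ steps we reach a subgroup $L_i=L_i^\perp$, and we put $L_i^t=L_i$ from then on. Let $\mathcal B_i$ be the common eigenbasis of $W(L_i)$. We record three properties.

(a) \emph{$\beta(e_{it})\ge1/q$.} Let $N=L_i^{t-1}$. Summing (\ref{eq:dual}) over $a\in N$ gives $\sum_{N^\perp}\beta^2=(D_i/|N|)\sum_N\beta^2$, and $D_i/|N|\ge2$. So the sum of $\beta^2$ over $N^\perp\setminus N$ is at least 1, and it has at most $q^2$ terms.

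(b) \emph{There is $\delta=\delta(q)\in(0,1)$ such that $\beta(a)\le1-\delta$ for all $a\in A_i\setminus L_i$.} Indeed, $\omega(a,e_{it})\ne1$ for some $t$. By (\ref{eq:dual}) and (a),
\[
D_i(1-\beta(a)^2)=\textstyle\sum_b\beta(b)^2(1-\operatorname{Re}\omega(a,b))\ge q^{-2}(1-\cos(2\pi/q)).
\]

(c) \emph{If $a\in(L_i^{t-1})^\perp$ and $b\in\{0,\pm e_{it}\}$, then $\beta(a)\beta(b-a)\le\beta(b)$. If also $a\notin L_i$, then $\beta(a)\beta(b-a)\le(1-\delta)\beta(b)$.} For $b=0$ this follows from (b). Otherwise $a$ and $b-a$ both lie in $(L_i^{t-1})^\perp$, and at least one is outside $L_i^{t-1}$. On that one, $\beta$ is at most $\beta(b)$. If $a\notin L_i$, both are outside $L_i$, and (b) bounds the other factor.

\medskip\noindent{\bf The Schmidt rank.}
Put $L^t=\bigoplus_iL_i^t$ and $L=\bigoplus_iL_i$. The Pauli groups of $H'$ and $H''$ pull back under $C$ to an orthogonal decomposition $A=A'\oplus A''$. Let $\pi$ be the projection onto $A'$. For $a\in L$ define a character of $L$ by
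\[
h_a(b)=\omega(\pi a,b)=\omega(\pi a,\pi b),
\]
and put $r_t=\ln|\{h_a:a\in L^t\}|$. The character $h_a$ is trivial exactly when $\pi a\in L$, that is, when $a\in(L\cap A')\oplus(L\cap A'')$. The Schmidt rank of the stabilizer state $Cx$ equals both $\dim H'/|L\cap A'|$ and $\dim H''/|L\cap A''|$. Its square is therefore $e^{r_{t_0}}$. As $r_0=0$, it suffices to prove
\begin{equation}\label{eq:rec}
r_t\le r_{t-1}+K_1\big(r_{t-1}+\ln(1/\epsilon)\big)
\end{equation}
for a constant $K_1=K_1(q)$.

Let $\rho',\rho''$ be the reduced density matrices of $Cu$, and put $\sigma=C^\dagger(\rho'\otimes\rho'')C$. Then $|\tr\sigma W(a)|=\beta(\pi a)\beta(a-\pi a)$. The largest eigenvalue of $\rho'$ is at least $\epsilon^2$, so $\langle u|\sigma|u\rangle=\tr\rho'^3\ge\epsilon^6$. Every positive definite $F$ satisfies $|u\rangle\langle u|\preceq\langle u|F^{-1}|u\rangle F$. Hence
\begin{equation}\label{eq:test}
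\epsilon^6\le\langle u|F^{-1}|u\rangle\,\tr(\sigma F).
\end{equation}

\noindent{\bf The test operator.}
Fix $t$. Write $h_i=h_{e_{it}}$ and $\beta_i=\beta(e_{it})$, for those $i$ where $e_{it}$ is defined. Let $\Delta$ be the group generated by the $h_i$, and let $S$ be a minimal set of indices that generates it. Then $|S|\le\log_2|\Delta|$ and $r_t\le r_{t-1}+\ln|\Delta|$.

Let $P_i$ be the phase multiple of $W(e_{it})$ with $\langle u|P_i|u\rangle=\beta_i$. For a constant $0<\tau\le1/2$ chosen below, put
\[
F=\prod_{i\in S}\Big(I+\frac\tau2(P_i+P_i^\dagger)\Big).
\]
Since $(1+y)^{-1}\le1-y+2y^2$ for $|y|\le1/2$, we have $\langle u|F^{-1}|u\rangle\le\prod_{i\in S}(1-\tau\beta_i+2\tau^2)$.

The terms of $F$ are indexed by $s\in\{0,\pm1\}^S$. The term $s$ is a phase times $(\tau/2)^{\sum|s_i|}W(a_s)$, where $a_s=\sum s_ie_{it}$. Let $F_0$ be the average of $W(\pi b)FW(\pi b)^\dagger$ over $b\in L^{t-1}$. Conjugation multiplies the term $s$ by $h_b(a_s)$. A fraction $e^{-r_{t-1}}$ of the $b$ have $h_b$ trivial, so $F\preceq e^{r_{t-1}}F_0$. Moreover $F_0$ consists of the terms with $\pi a_s\in(L^{t-1})^\perp$, and for these terms (c) applies in every coordinate.

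Let $w(s)$ be the number of indices $m$ with $(\pi a_s)_m\notin L_m$. Equivalently, it counts the $m$ for which $h_{a_s}$ is nontrivial on $L_m$. We obtain
\[
\tr(\sigma F_0)\le\prod_{i\in S}(1+\tau\beta_i)\cdot\mathbb E\,(1-\delta)^{w(s)} .
\]
Here the $s_i$ are independent, and take the values $0,1,-1$ with probabilities proportional to $1,\tau\beta_i/2,\tau\beta_i/2$. Since $(1+\tau\beta_i)(1-\tau\beta_i+2\tau^2)\le1+3\tau^2$, inequality (\ref{eq:test}) gives
\begin{equation}\label{eq:mid}
\epsilon^6\le\exp\big(r_{t-1}+3\tau^2\log_2|\Delta|\big)\ \mathbb E\,(1-\delta)^{w(s)} .
\end{equation}

\noindent{\bf The expectation.}
Let $R$ be a random set containing each index $m$ independently with probability $\delta$. The expectation in (\ref{eq:mid}) is the probability that $h_{a_s}=\prod h_i^{s_i}$ is trivial on $L_R=\bigoplus_{m\in R}L_m$.

Fix $R$, restrict all characters to $L_R$, and let $\Delta_R$ be the restriction of $\Delta$. Order $S$, and call $i$ \emph{new} if $h_i$ is not generated by the earlier $h_j$. Each $h_i$ has order at most $q$, so at least $\log_q|\Delta_R|$ indices are new. Reveal the $s_i$ from last to first. The event requires $\prod_{j\ge i}h_j^{s_j}\in\langle h_j:j<i\rangle$ for each $i$. At a new index, at most one of $s_i=0$ and $s_i=1$ meets this requirement. By (a), each of these values has probability at least $\theta=\tau/(3q)$. So, given $R$, the event has probability at most $(1-\theta)^{\log_q|\Delta_R|}$.

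Let $J$ be the set of $m$ for which some element of $\Delta$ is trivial on $L_1,\dots,L_{m-1}$ but not on $L_m$. Then $|J|\ge\log_q|\Delta|$, because $|L_m|\le q$. Also $|\Delta_R|\ge2^{|R\cap J|}$. Therefore
\[
\mathbb E\,(1-\delta)^{w(s)}\le\mathbb E\Big(1-\frac\theta{\log_2q}\Big)^{|R\cap J|}=\Big(1-\frac{\delta\theta}{\log_2q}\Big)^{|J|}\le|\Delta|^{-c\tau},
\]
where $c>0$ depends only on $q$. Choose $\tau$ so that $3\tau/\ln2\le c/2$. Then (\ref{eq:mid}) gives $(c\tau/2)\ln|\Delta|\le r_{t-1}+6\ln(1/\epsilon)$, which proves (\ref{eq:rec}).
\end{proof}

\subsection{The Algorithm}

\begin{lemma}\label{lem:dp}
Let $\psi$ be a stabilizer state on $n$ wires of bounded dimension, given by a Clifford circuit. Suppose its Schmidt rank is at most $R$ between the first $m$ wires and the rest, for every $m$. Then $\langle v_1\otimes\cdots\otimes v_n|\psi\rangle$ can be computed in time polynomial in $R$ and the input size.
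\end{lemma}

\begin{proof}
For a basis string $y$ on the first $m$ wires, let $\psi_y=(\langle y|\otimes I)\psi$. The nonzero $\psi_y$ are common eigenvectors of one maximal commuting group of Pauli operators. So any two are proportional or orthogonal, and they span a space of dimension at most $R$. Their inner products are computed by Theorem~\ref{thm:GK}.

Maintain $(\langle v_1\otimes\cdots\otimes v_m|\otimes I)\psi$ as a combination of at most $R$ vectors $\psi_y$. To increase $m$, expand $v_{m+1}$ in the standard basis, discard zero terms, and merge proportional ones.
\end{proof}

We now prove part 1 of Theorem~\ref{thm:main}. Inverses of adapted gates are adapted, so by (\ref{eq:swap}) it suffices to treat $\Hadd(\G)$. Give every color one more free register, of dimension $q$, on which the gates act trivially. The vector $\phi$ in (\ref{eq:cut}) then becomes a unary. So it suffices to estimate $\langle v|C|u\rangle$ for a circuit $C$ and products of unaries $u,v$. We keep writing $q$ for the domain size.

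Let $u_\bc,v_\bc$ be the components of $u,v$ in $V_\bc$. They are product vectors. The circuit maps $V_\bc$ onto $V_{\bc'}$, where $\bc\mapsto\bc'$ is a bijection that can be computed gate by gate.

Fix $\bc$. Follow each free register through the circuit, multiply the unitaries it meets, and apply their product at the start. Then factor the free registers into prime registers. What remains of $C$ on $V_\bc$ is a Clifford circuit, since a permutation of registers is Clifford. Apply Lemma~\ref{lem:basis} to the modified and normalized input. Undoing the initial one-wire unitaries gives an orthonormal product basis $\mathcal B_\bc$ of $V_\bc$.

Call $\bc$ \emph{good} if, for $x\in\mathcal B_\bc$, the stabilizer state $Cx$ has Schmidt rank at most $\epsilon^{-K}$ across every cut of Lemma~\ref{lem:dp}. These ranks do not depend on $x$, and are computed by linear algebra over prime fields. If $\bc$ is not good, Lemma~\ref{lem:basis} gives
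\begin{equation}\label{eq:bad}
|\langle v|C|u_\bc\rangle|\le\epsilon\,\|u_\bc\|\,\|v_{\bc'}\| .
\end{equation}

The bases $\mathcal B_\bc$ together form an orthonormal basis of $V^{\otimes n}$. We use the sampling estimator of~\cite{VdN} in this basis. Sample $\bc$, and then $x\in\mathcal B_\bc$, so that $x$ has probability $|\langle x|u\rangle|^2$. Both steps sample from product distributions. If $\bc$ is not good, output 0. Otherwise output $\langle v|C|x\rangle/\langle u|x\rangle$, computed by Lemma~\ref{lem:dp}.

The mean of the output is the sum of $\langle v|C|u_\bc\rangle$ over the good $\bc$. By (\ref{eq:bad}) and the Cauchy--Schwarz inequality, it is within $\epsilon$ of $\langle v|C|u\rangle$. The second moment is at most $\sum_x|\langle v|C|x\rangle|^2=1$. So the average of $O(\epsilon^{-2})$ trials has error at most $2\epsilon$ with probability at least $3/4$.

Apart from normalizing factors, all numbers lie in a fixed number field and have polynomial length. In particular the comparisons that define the $e_{it}$ can be made exactly. Sampling to polynomially many bits changes the success probability negligibly. This proves part 1.

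\section{BQP-hardness}

The proof has three stages. In Section~\ref{sec:sep} we separate the domain into colors and layers, as far as $\G$ permits. Each layer gives a sequence of groups that preserves no proper nontrivial algebra of one-site operators.

In Sections~\ref{sec:rec} to~\ref{sec:large} we show that such a sequence permutes registers, or is Clifford, or generates a large Lie group. One observation is used repeatedly. Suppose the circuits preserve a quantity that is multiplicative over sites and extremal only at the identity. Then its next value is attained only by operators on a single site. So the circuits map one-site operators to sums of one-site operators, which forces them to permute registers.

In Section~\ref{sec:qubits} we use the large Lie group and the unaries to simulate arbitrary quantum circuits.

\subsection{Separating the Domain}\label{sec:sep}

Consider decompositions
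\[
V=\bigoplus_{c\in\Lambda}V_c,\qquad V_c=\bigotimes_{\kappa}V_{c,\kappa},
\]
such that every gate $U$ maps each $V_\bc$ onto some $V_{\bc'}$, up to a phase, by a tensor product of unitaries
\[
U_\kappa:\textstyle\bigotimes_iV_{c_i,\kappa}\to\bigotimes_iV_{c'_i,\kappa}.
\]
The indices $\kappa$ are called \emph{layers}. We require that each layer have $\dim V_{c,\kappa}>1$ for some $c$. One color and one layer give such a decomposition, and there are never more than $q$ colors or $q$ layers. Fix a decomposition with the most colors and, subject to that, the most layers. As in Remark 1, we may take it algebraic.

\begin{definition}
A \emph{system} on a Hilbert space $Y$ of dimension $d\ge2$ is a sequence of groups $G_n\le U(Y^{\otimes n})$ such that $G_n$ contains the permutations of the $n$ factors and $G_n\otimes I\subseteq G_{n+1}$.

A unital $*$-subalgebra $\fA\subseteq\End(Y)$ is \emph{invariant} if each $G_n$ normalizes $\fA^{\otimes n}$. The system is \emph{primitive} if the only invariant subalgebras are $\C I$ and $\End(Y)$.

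The system is \emph{free} if $Y$ is a product of registers such that each $G_n$ permutes, by conjugation, the operator algebras of the registers of $Y^{\otimes n}$. It is \emph{Clifford} if $Y$ is a product of prime registers for which each $G_n$ consists of Clifford unitaries.
\end{definition}

Fix a layer $\kappa$, and put $Y_c=V_{c,\kappa}$ and $Y=\bigotimes_cY_c$. Take $n|\Lambda|$ wires, $n$ of each color. Consider the circuits over $\G\cup\G^{-1}$ that return every wire to its color. Let $G_n$ consist of their $\kappa$-components, multiplied by arbitrary phases. This is a system on $Y$, the \emph{system of the layer}.

\begin{lemma}\label{lem:layers}
The system of every layer is primitive. If each of these systems is free or Clifford, then $\G$ is adapted to a splitting.
\end{lemma}

\begin{proof}
We use two kinds of elements. First, $G_2$ contains the exchange $\sigma_c$ of the two copies of $Y_c$ in $Y\otimes Y$. Second, let a gate $U$ send $\bc$ to $\bc'$. Apply $U$ to wires colored $\bc$, apply $U^{-1}$ to other wires colored $\bc'$, and exchange the two groups of wires. All colors are restored. The resulting element of $G_n$ conjugates an operator $x$ on the first group to $U_\kappa xU_\kappa^\dagger$ on the second. So any structure on the spaces $Y_c$ that is preserved by all $G_n$ is preserved by every $U_\kappa$.

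Let $\fA$ be invariant and $x\in\fA$. Then $\sigma_c(x\otimes I)\sigma_c\in\fA\otimes\fA$, so all slices of $x$ in $\End(Y_c)$ lie in $\fA$. Hence $\fA=\bigotimes_c\fA_c$ with $\fA_c\subseteq\End(Y_c)$. Each $U_\kappa$ then conjugates $\bigotimes_i\fA_{c_i}$ onto $\bigotimes_i\fA_{c_i'}$.

If some $\fA_c$ has a nontrivial center, the minimal central projections of these algebras refine the colors. This contradicts our choice. So $Y_c=Y_c'\otimes Y_c''$ with $\fA_c=\End(Y'_c)$, and every $U_\kappa$ is a tensor product accordingly. Unless $\fA$ is $\C I$ or $\End(Y)$, this splits the layer in two, again a contradiction.

Suppose the system is free, and let $\mathfrak r$ be the algebra of a register of $Y$. Then $\sigma_c(\mathfrak r\otimes I)\sigma_c$ lies in the first or the second copy of $Y$. Accordingly $\mathfrak r$ acts trivially on $Y_c$, or only on $Y_c$. So each $Y_c$ is a product of registers, and the $U_\kappa$ permute these registers.

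Suppose the system is Clifford, and let $P$ be a Pauli operator on $Y$. Then $\sigma_c(P\otimes I)\sigma_c$ is a product of two Pauli operators. So $P$ is the product of a Pauli operator acting only on $Y_c$ and one acting trivially on $Y_c$. Thus the Pauli group of $Y$ is a product of Pauli groups of the $Y_c$, and the $U_\kappa$ are Clifford.

Collecting the registers of all layers gives the splitting.
\end{proof}

\subsection{Recognizing the Tractable Systems}\label{sec:rec}

\begin{lemma}\label{lem:free}
Let $G$ be a primitive system, and let $\fa\subseteq\End(Y)$ be a subspace not contained in $\C I$. If each $G_n$ normalizes $\C I+\sum_i\fa^{(i)}$, then $G$ is free.
\end{lemma}

\begin{proof}
Let $\fl$ be the Lie algebra generated by the traceless parts of the elements of $\fa$ and $\fa^\dagger$. Then $G_n$ normalizes $\sum_i\fl^{(i)}$. So the unital algebra generated by $\fl$ is invariant, and it must be $\End(Y)$.

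An irreducible Lie algebra of traceless matrices is semisimple. The simple ideals of $\fl$ are closed under adjoints, and generate commuting algebras that together generate $\End(Y)$. These are the algebras of the registers in a factorization of $Y$. Finally, $G_n$ permutes the simple ideals of $\sum_i\fl^{(i)}$.
\end{proof}

A \emph{permuted family} is a finite set $\mathcal X$ of nonzero subspaces of $\End(Y)$, containing $\C I$ and at least one other member, such that each $G_n$ permutes the spaces $X_1\otimes\cdots\otimes X_n$ with $X_i\in\mathcal X$ by conjugation.

\begin{lemma}\label{lem:cliff}
A primitive system that has a permuted family is free or Clifford.
\end{lemma}

\begin{proof}
Assume the system is not free. We first prove the following claim. Let $\mathcal X$ be a permuted family. Let $f:\mathcal X\to[1,\infty]$ satisfy $f(\C I)=1$, and suppose $\prod_if(X_i)$ is preserved by each $G_n$. \emph{Then the members with $f=1$ generate $\End(Y)$ as a $*$-algebra, or $f=\infty$ on all members other than $\C I$.}

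The members with $f=1$ generate an invariant subalgebra. Suppose it is $\C I$, and let $\mu>1$ be the least value of $f$ on the other members. If $\mu<\infty$, the products of weight $\mu$ are those with one factor of weight $\mu$ and all other factors $\C I$. Lemma~\ref{lem:free} then shows that the system is free. This proves the claim.

Apply the claim with $f=\dim$. The lines in $\mathcal X$ generate $\End(Y)$, and so form a permuted family. Apply it to these lines with $f(\C x)=\|x\|\big(\tr(x^\dagger x)/d\big)^{-1/2}$, where $\|x\|$ is the operator norm. We find that the lines spanned by unitaries generate $\End(Y)$.

Let $\Sigma$ be the closed group generated by the unitaries on these lines. Each $G_n$ normalizes the group $\{P_1\otimes\cdots\otimes P_n:P_i\in\Sigma\}$, and hence its Lie algebra. By Lemma~\ref{lem:free}, the Lie algebra of $\Sigma$ is scalar. So $\bar\Sigma=\Sigma/\text{phases}$ is finite. Its elements form a permuted family of lines, and $G_n$ acts on $\bar\Sigma^n$ by automorphisms.

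The claim with $f(\C P)=d/|\tr P|$ shows that all nonscalar elements of $\Sigma$ are traceless. So $\bar\Sigma$ gives an orthogonal basis of $\End(Y)$. Next let $f$ be the size of the conjugacy class in $\bar\Sigma$. The claim shows that the center of $\bar\Sigma$ spans $\End(Y)$, so $\bar\Sigma$ is abelian.

For a prime $p$ dividing $|\bar\Sigma|$, the elements of order dividing $p$ span an invariant subalgebra other than $\C I$. So $\bar\Sigma$ is a vector space over $\mathbb F_p$. Its commutator form is nondegenerate, since $\Sigma$ is irreducible. A symplectic basis identifies $Y$ with $(\C^p)^{\otimes r}$ and $\Sigma$ with the Pauli group.
\end{proof}

\subsection{Invariant Signatures}\label{sec:inv}

In this subsection and the next, $G$ is a primitive system that is neither free nor Clifford.

To remove phases we pass to a subsystem. Let $\Gamma_n\le G_n$ be generated by the permutations and the elements $g\otimes g^{-1}\otimes I$, with $g\in G_k$ and $2k\le n$. On operators of the first $k$ factors, conjugation by such an element is conjugation by $g$. So the system $\Gamma$ is also primitive, and neither free nor Clifford.

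Let $T$ be a tensor each of whose legs is a copy of $Y$ or of its conjugate $\bar Y$. Each leg of $T^{\otimes n}$ is a copy of $Y^{\otimes n}$ or $\bar Y^{\otimes n}$. We let $g\in\Gamma_n$ act on all legs at once, by $g$ or $\bar g$. Call $T$ an \emph{invariant signature} if $\Gamma_n$ fixes $T^{\otimes n}$ for every $n$. Call $T$ \emph{nondegenerate} if, for each leg, the flattening between that leg and the others has rank $d$.

\begin{fact}\label{fact:factor}
If a nonzero invariant signature factors as $T'\otimes T''$ over two sets of legs, then $T'$ and $T''$ are invariant.
\end{fact}

\begin{proof}
The line through $T'^{\otimes n}$ is preserved by $\Gamma_n$. For $g\in G_k$, this says that $(gT'^{\otimes k})\otimes(g^{-1}T'^{\otimes k})$ is proportional to $T'^{\otimes2k}$. So $T'^{\otimes k}$ is an eigenvector of $g$, and $g\otimes g^{-1}$ fixes $T'^{\otimes2k}$. Permutations fix every tensor power.
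\end{proof}

\begin{lemma}\label{lem:binary}
Every nondegenerate invariant signature is a tensor product of binary invariant signatures.
\end{lemma}

\begin{proof}
Normalize $T$ to a unit vector, and let $\rho_S$ be its reduced density matrix on a set $S$ of legs. Each $\rho_i$ is invertible. The operator $\rho_S^{\otimes n}$ commutes with the action of $\Gamma_n$ on these legs, and so do the powers of $\rho_i^{\otimes n}$. Conjugating $T$ if necessary, we may assume that any one chosen leg is a copy of $Y$.

\medskip\noindent{\bf Two legs.}
We show that $\rho_{ij}$ has rank one or equals $\rho_i\otimes\rho_j$. Write $\rho_{ij}=\sum_k|w_k\rangle\langle w_k|$, and view each $w_k$ as a $d\times d$ matrix. Then $\rho:=\sum w_kw_k^\dagger=\rho_i$ and $\sigma:=\sum w_k^\dagger w_k=\rho_j^{\tt T}$. Define
\[
\Phi(x)=\sigma^{-1/2}\Big(\sum_kw_k^\dagger xw_k\Big)\sigma^{-1/2},\qquad
\Phi^*(y)=\rho^{-1/2}\Big(\sum_kw_kyw_k^\dagger\Big)\rho^{-1/2}.
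\]
The sum in $\Phi(x)$ is the transpose of $\tr_i((x\otimes I)\rho_{ij})$. Both maps are unital and completely positive. They are adjoint for the inner products $\tr(x^\dagger\rho^{1/2}x'\rho^{1/2})$ and $\tr(y^\dagger\sigma^{1/2}y'\sigma^{1/2})$.

So $\Psi=\Phi^*\Phi$ is self-adjoint, has spectrum in $[0,1]$, and preserves the state $\tr(\rho\,\cdot)$. Also $\Psi^{\otimes n}$ commutes with conjugation by $\Gamma_n$.

The fixed space $\fA$ of $\Psi$ is a $*$-algebra. Indeed, for $x\in\fA$ the operator $\Psi(x^\dagger x)-x^\dagger x$ is positive semidefinite by the Schwarz inequality, and has expectation zero in $\rho$. Thus $x^\dagger x\in\fA$, and polarization gives all products. The fixed space of $\Psi^{\otimes n}$ is $\fA^{\otimes n}$, so $\fA$ is invariant. There are two cases.

If $\fA=\End(Y)$, then $\Psi$ is the identity. So all its Kraus operators $\rho^{-1/2}w_l\sigma^{-1/2}w_k^\dagger$ are scalars. One of them is nonzero, so some $w_k$ is invertible. Then all $w_l$ are multiples of one matrix, and $\rho_{ij}$ has rank one.

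If $\fA=\C I$, let $\lambda<1$ be the next eigenvalue of $\Psi$, with eigenspace $\fa$. If $\lambda>0$, the $\lambda$-eigenspace of $\Psi^{\otimes n}$ is $\sum_m\fa^{(m)}$, and Lemma~\ref{lem:free} makes $\Gamma$ free. So $\lambda=0$. Then $\Phi(x)=\tr(\rho x)I$, which means $\rho_{ij}=\rho_i\otimes\rho_j$.

When $\rho_{ij}$ has rank one, $T$ has a binary factor on the legs $i,j$. Remove such factors, using Fact~\ref{fact:factor}. It remains to rule out a nondegenerate $T$, with at least one leg, for which $\rho_{ij}=\rho_i\otimes\rho_j$ for all pairs.

\medskip\noindent{\bf Three or more legs.}
Such a $T$ is a pure state, while $\bigotimes_i\rho_i$ is not. Take a minimal set $S=\{1,\dots,m\}$ of legs with $\rho_S\ne\bigotimes_{i\in S}\rho_i$. Then $m\ge3$. By minimality, the difference of these two operators has zero partial trace over each leg. Therefore
\[
\tau:=\Big(\bigotimes_{i\in S}\rho_i^{-1}\Big)\rho_S=I^{\otimes m}+\tau_1,\qquad 0\ne\tau_1\in\bigotimes_{i\in S}N_i,
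\]
where $N_i=\{x:\tr(\rho_ix)=0\}$ does not contain $I$. Conjugation by $\Gamma_n$ fixes $\tau^{\otimes n}$.

View $\tau$ as a ternary tensor in $X_1\otimes X_2\otimes X_3$. Here $X_1$ and $X_2$ are the spans of its slices on legs 1 and 2, and $X_3$ is the span of its slices on the remaining legs together. We use its centroid (see~\cite{JLP}),
\[
Z(\tau)=\{x\in\End(X_1):\ x_1\tau=y_2\tau=z_3\tau\text{ for some }y,z\},
\]
where a subscript names the factor acted on. The map $x\mapsto x_1\tau$ is injective. The set $Z(\tau)$ is an algebra, and it is commutative because
\[
x_1x_1'\tau=x_1y_2'\tau=y_2'z_3\tau=z_3x_1'\tau=x_1'x_1\tau .
\]

The space $Z(\tau)\tau$ is the intersection of the three spaces $\End(X_j)\tau$. For $\tau^{\otimes n}$, each of these three spaces is replaced by its $n$-th tensor power. Hence $Z(\tau^{\otimes n})=Z(\tau)^{\otimes n}$. The primitive idempotents of this commutative algebra are the tensor products of those of $Z(\tau)$, and $\Gamma_n$ permutes their images.

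The projection of $X_1$ onto $\C I$ along $X_1\cap N_1$ sends $\tau$ to $I^{\otimes m}$. So do the corresponding projections of $X_2$ and $X_3$. It is therefore an idempotent of $Z(\tau)$. It has rank one, and it is not the identity, as $\tau_1\ne0$. So the images of the primitive idempotents of $Z(\tau)$ form a permuted family. This contradicts Lemma~\ref{lem:cliff}.
\end{proof}

\subsection{A Large Group}\label{sec:large}

\begin{lemma}\label{lem:large}
For all large $n$ there is an irreducible $\Gamma_n$-submodule $M\subseteq Y^{\otimes n}$, of dimension at least $d^n/n^{O(1)}$, such that the Zariski closure of $\Gamma_n$ in $GL(M)$ contains $SL(M)$, $SO(M)$ or $Sp(M)$.
\end{lemma}

\begin{proof}
The commutant of $\Gamma_n$ lies in that of the permutations, which has dimension at most $(n+1)^{d^2}$. So $Y^{\otimes n}$ has at most that many irreducible summands. Let $M$ be a largest one.

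Put $E=Y^{\otimes4}\otimes\bar Y^{\otimes4}$, and let $\mathcal N_n$ be the space of $\Gamma_n$-fixed vectors in $E^{\otimes n}$. Its elements are symmetric under permutations of the $n$ factors. Let $\mathcal I_n$ be its annihilator among the homogeneous polynomials of degree $n$ on $E$. A slice of an element of $\mathcal N_{n+1}$ along the last factor lies in $\mathcal N_n$. So $\mathcal I=\bigoplus\mathcal I_n$ is an ideal, as in~\cite{Iv}. Its zeros are the invariant signatures in $E$.

Take an irredundant homogeneous primary decomposition $\mathcal I=\bigcap_jQ_j$. Then $\mathcal N_n=\sum_j(Q_j)_n^\perp$. We examine the summands in two cases.

\medskip\noindent{\bf Case 1: $Q_j$ has a nondegenerate zero $T_0$.}
By Lemma~\ref{lem:binary}, $T_0$ is a product of four invertible binary signatures. Choose one leg of each, and let $E_1$ be the product of the chosen legs. Then $E$ is a space of linear maps into $E_1$, and $T_0$ is invertible.

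The linear change of variables $T\mapsto x=TT_0^{-1}$ identifies $E$ with $\End(E_1)$. Since $T_0$ is invariant, it identifies $\mathcal I$ with the ideal generated by the equations $x^{\otimes n}g=gx^{\otimes n}$, for all $n$ and $g\in\Gamma_n$. Over any commutative $\C$-algebra, the invertible solutions of these equations form a group. By Cartier's theorem, the scheme defined by $\mathcal I$ is reduced at $T_0$.

Hence $Q_j$ is prime, and $(Q_j)_n^\perp$ is spanned by the powers $T^{\otimes n}$ of its zeros. The nondegenerate zeros are dense among these, so their powers suffice. Each of them is a product of four binary invariant signatures.

\medskip\noindent{\bf Case 2: all zeros of $Q_j$ are degenerate.}
The zero set is irreducible, so it is degenerate in one fixed leg. Say $E=Y\otimes E'$, with $Y$ that leg; a conjugate leg is treated in the same way. Let $\mathcal J$ be the ideal of $d\times d$ minors of this flattening. Then $\mathcal J^m\subseteq Q_j$ for some $m$ independent of $n$.

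By the Cauchy formula, $\operatorname{Sym}^n(Y\otimes E')=\bigoplus_\lambda S_\lambda Y\otimes S_\lambda E'$. The highest weight polynomial of type $\lambda$ is a product of minors, $\lambda_d$ of which have size $d$. So $\mathcal J^m$ contains every component with $\lambda_d\ge m$, and $(Q_j)_n^\perp$ lies in the components with $\lambda_d<m$.

Consequently the slices of $(Q_j)_n^\perp$ on this leg lie in the isotypic components of $Y^{\otimes n}$ with $\lambda_d<m$. There are polynomially many such $\lambda$, and each $S_\lambda Y$ has polynomial dimension. Its multiplicity is at most the multinomial coefficient $\binom n\lambda\le n^m(d-1)^n$. So the slices span a space of dimension at most $n^{O(1)}(d-1)^n$.

This span is a $\Gamma_n$-submodule, because $(Q_j)_n^\perp$ consists of fixed vectors. For large $n$ its dimension is less than $\dim M$, so it is orthogonal to the irreducible module $M$. Thus $(Q_j)_n^\perp$ projects to zero in $M^{\otimes4}\otimes\bar M^{\otimes4}$.

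\medskip
The fixed vectors of $M^{\otimes4}\otimes\bar M^{\otimes4}$ are the projections of $\mathcal N_n$. By the two cases, they are spanned by products of four fixed vectors of $M\otimes\bar M$, $M\otimes M$ or $\bar M\otimes\bar M$.

By Schur's lemma, the only fixed vector of $M\otimes\bar M$ up to a scalar is the identity. If $M$ is not self-dual, the other two spaces have none; put $\mathbf H=GL(M)$. If $M$ is self-dual, they contain one nondegenerate form and its dual, symmetric or alternating; let $\mathbf H$ be its isometry group. In both cases $\Gamma_n$ acts through $\mathbf H$, and $\mathbf H$ fixes all these products. The Zariski closure of a group of unitaries is reductive, so Theorem~\ref{thm:GT} completes the proof.
\end{proof}

Suppose now that $\G$ is adapted to no splitting. By Lemma~\ref{lem:layers}, some layer $\kappa$ has a primitive system that is neither free nor Clifford. The Lie algebra of a compact group complexifies to that of its Zariski closure. So by Lemma~\ref{lem:large}, the closure of $G_n$ modulo phases has a simple subquotient of rank at least $d^n/n^{O(1)}$. That closure is itself a subquotient of the closed group of circuits on $n|\Lambda|$ wires. This proves Theorem~\ref{thm:group}.

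\subsection{Reduction From Quantum Circuits}\label{sec:qubits}

We keep this layer $\kappa$, and write $Y_\bc=\bigotimes_iY_{c_i}$ for any string of colors. For each color $c$, fix a finite set of algebraic unit vectors $\alpha\in Y_c$ whose projectors span $\End(Y_c)$. We call them \emph{probes}.

Let $H$ be a skew-Hermitian operator on $Y_\bc$ with algebraic entries. Call $H$ \emph{realizable} if, given $t\in[-1,1]$ and $\eta>0$, one can construct the following in time polynomial in $1/\eta$. First, a circuit over $\G\cup\G^{-1}$ on wires colored $\bc$ and some additional wires, which restores all colors. Second, a product $\alpha$ of probes on the additional wires. We require the $\kappa$-component $g$ of the circuit, with a suitable phase, to satisfy
\[
\|g(\psi\otimes\alpha)-(e^{tH}\psi)\otimes\alpha\|\le\eta\qquad\text{for all unit vectors }\psi .
\]
When such circuits are composed with fresh additional wires, the errors add. Let $\fh_\bc$ be the complex span of the realizable operators. It contains $I$ and is closed under adjoints.

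\begin{lemma}\label{lem:closed}
Each $\fh_\bc$ is a Lie algebra, and its algebraic skew-Hermitian elements are realizable. The family $(\fh_\bc)$ is closed under adding idle wires, conjugating by $\kappa$-components of circuits, and taking slices. Some $\fh_\bc$ contains a nonscalar operator.
\end{lemma}

\begin{proof}
The Lie--Trotter formulas realize commutators, and linear combinations with real algebraic coefficients, at polynomial cost. Idle wires and conjugation by a fixed circuit cause no difficulty.

For slices we connect a unary to $H$, in the manner of the reference states of~\cite{MM}. Let $\alpha$ be a probe on one wire, and put $H'=\langle\alpha|H|\alpha\rangle$. Apply $e^{tH/N}$ a total of $N$ times, each time with a fresh copy of $\alpha$ on that wire. The compression of this unitary to the state $\alpha^{\otimes N}$ is
\[
\big(\langle\alpha|e^{tH/N}|\alpha\rangle\big)^N=e^{tH'}+O(1/N).
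\]
Since $e^{tH'}$ is unitary, the error as a vector is $O(N^{-1/2})$. So $H'$ is realizable. The functionals $\langle\alpha|\cdot|\alpha\rangle$ span all linear functionals on $\End(Y_c)$, so we obtain all slices.

By Lemma~\ref{lem:large}, for some $n$ the identity component of the closure of $G_n$ is not abelian. Its commutator subgroup $S$ is compact, connected and semisimple. The Lie algebra of $S$ has an algebraic basis, because the closure of $G_n$ is a real algebraic group with a dense set of algebraic points. Commutators of elements of $G_n$ in the identity component generate a dense subgroup of $S$. The pairs that densely generate $S$ form a nonempty open set~\cite{Fie}, so finitely many of these commutators suffice. By Theorem~\ref{thm:SK}, each element of the algebraic basis is realizable.
\end{proof}

\begin{lemma}\label{lem:two}
For some color $c$, the space $Y_c$ has a register $R$ such that $\fh_{(c,c)}\supseteq\End(R)\otimes\End(R)$.
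\end{lemma}

\begin{proof}
Let $\fl_c$ be the traceless part of $\fh_{(c)}$, and let $\fA_c$ be the unital algebra it generates. By Lemma~\ref{lem:closed},
\[
\C I+\sum_i\fl_{c_i}^{(i)}\ \subseteq\ \fh_\bc\ \subseteq\ \bigotimes_i(\C I+\fl_{c_i}).
\]
So $\fh_\bc$ generates $\bigotimes_i\fA_{c_i}$. It follows that $\bigotimes_c\fA_c$ is an invariant subalgebra of the system, other than $\C I$. By primitivity, $\fA_c=\End(Y_c)$ for every $c$. As in Lemma~\ref{lem:free}, $Y_c$ is then a product of registers, one for each simple ideal of $\fl_c$.

If the left inclusion were always an equality, Lemma~\ref{lem:free} with $\fa=\sum_c\fl_c$ would make the system free. So some element of some $\fh_\bc$ has a nonzero part that is traceless on two given wires. Slice away the other wires and subtract the one-wire terms. We obtain colors $c,c'$ with $\fh_{(c,c')}\cap(\fl_c\otimes\fl_{c'})\ne0$.

This intersection is a module for $\fl_c\oplus\fl_{c'}$. The space $\fl_c\otimes\fl_{c'}$ is the direct sum of the pairwise nonisomorphic irreducible modules $\fm\otimes\fm'$, where $\fm,\fm'$ range over the simple ideals. So $\fh_{(c,c')}$ contains one of them. Let $R$ be the register of $\fm$.

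For $a\in\fm$ and $b,b'\in\fm'$, we have $[a\otimes b,a\otimes b']=a^2\otimes[b,b']$. Taking a slice gives $a^2\in\C I+\fl_c$. Since $a^2$ acts only on $R$, it lies in $\C I+\fm$. So $\C I+\fm$ is closed under squares and commutators. It is therefore an associative algebra, and equals $\End(R)$.

Finally, on wires colored $(c,c',c)$,
\[
[a\otimes b\otimes I,\ I\otimes b'\otimes a']=a\otimes[b,b']\otimes a'\qquad(a,a'\in\fm).
\]
Slicing away the middle wire gives $\fm\otimes\fm\subseteq\fh_{(c,c)}$.
\end{proof}

We can now prove part 2 of Theorem~\ref{thm:main}. The register $R$ is defined over the algebraic numbers, since $\fl_c$ is. Choose orthonormal algebraic vectors $|0\rangle,|1\rangle\in R$.

Take a quantum circuit with $s$ gates that decides a BQP problem with error at most $1/10$. We may assume that it starts with all qubits in $|0\rangle$, and uses the Hadamard gate, $\operatorname{diag}(1,e^{i\pi/4})$ and controlled-$Z$. Each of these gates is $e^{\pi H}$ for an algebraic skew-Hermitian $H$.

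Represent each qubit by the register $R$ on a wire of color $c$. By Lemmas~\ref{lem:closed} and~\ref{lem:two}, each gate can be implemented with error $1/(100s)$ by a circuit of size polynomial in $s$. Extend $|0\rangle$ and the probes to unaries by fixed algebraic vectors in the other tensor factors of their colors. This uses a fixed finite set of unaries.

The whole circuit restores all colors, and acts as a tensor product over the layers. So the other layers do not affect a measurement of $R$. Let $\Pi$ be $|1\rangle\langle1|$ on the register $R$ of $V_c$, and zero on the other colors. The probability that the output wire passes $\Pi$ is within $1/50$ of the original acceptance probability.

By Fact~\ref{fact:inv} we may replace the inverse gates by gates of $\G$, changing this probability by at most another $1/50$. Hence $\Acc(\G)$ is BQP-hard. By (\ref{eq:swap}) and Fact~\ref{fact:inv}, the same probability is approximated by a sum of at most $q$ values of acyclic grids, again with unaries from a fixed finite set. Hence $\Hadd(\G)$ is BQP-hard as well. This completes the proof of Theorem~\ref{thm:main}.

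\end{document}
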